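\documentclass[12pt,a4paper]{article}
\usepackage[left=28mm,top=25mm,right=28mm,bottom=30mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{question}{Question}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Factor of i.i.d.\ Schreier decorations and edge colorings\\ of highly non-amenable networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every $2d$-regular unimodular random network whose spectral radius is below an absolute constant has a factor of i.i.d.\ Schreier decoration. Under the analogous condition, every network with degrees at most $\Delta$, bipartite or not, has a factor of i.i.d.\ proper edge coloring with $\Delta$ colors. No assumption is made on girth or symmetry.

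The proof finds exactly regular spanning subforests and uses them to absorb the remaining edges. We also show that a one-ended network can fail to have either decoration. In particular, K\H{o}nig's line coloring theorem fails for one-ended hyperfinite graphings, which answers a question of Bowen, Kun and Sabok.
\end{abstract}

\section{Introduction}\label{sec:intro}

By Petersen's theorem, the edges of a finite $2d$-regular graph can be oriented and colored with $d$ colors so that each color enters and leaves each vertex once. This structure is called a \emph{Schreier decoration}, since it encodes an action of the free group $F_d$. T\'oth \cite{Toth} proved that every $2d$-regular unimodular random network has an invariant random Schreier decoration. He asked which networks have one that is a factor of i.i.d.\ (FIID), that is, one that the vertices can compute from independent random labels.

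Our main result gives a positive answer for all networks that are far enough from being amenable. Write $\|G\|$ for the norm of the adjacency operator of a graph $G$ on $\ell^2(V(G))$. The \emph{spectral radius} of a $D$-regular graph is $\rho(G)=\|G\|/D$, and $G$ is non-amenable if $\rho(G)<1$. Throughout, graphs are simple and have bounded degree, and ``network'' means ``unimodular random network''. The remaining definitions are in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:main}
There is an absolute constant $\rho_0>0$ such that every $2d$-regular network $G$ with $\rho(G)\le\rho_0$ has a FIID Schreier decoration.
\end{theorem}

We deduce this from an optimal edge coloring theorem, which needs neither regularity nor bipartiteness.

\begin{theorem}\label{thm:coloring}
There is an absolute constant $c_0>0$ such that every network $G$ with degrees at most $\Delta$ and $\|G\|\le c_0\Delta$ has a FIID proper edge coloring with $\Delta$ colors.
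\end{theorem}

In the regular case Theorem~\ref{thm:coloring} partitions all the edges into FIID perfect matchings. Lyons and Nazarov \cite{LN} found one FIID perfect matching in every bipartite non-amenable Cayley graph. Bencs, Hru\v{s}kov\'a and T\'oth \cite{BHT2} and Thornton \cite{Thornton} found FIID balanced orientations under expansion assumptions. These are flow problems, which can be solved with augmenting paths. Edge coloring is not one: the last two colors must alternate along bi-infinite lines, and a line has no FIID alternating coloring.

Accordingly, the earlier general theorems use an extra color. Cs\'oka, Lippner and Pikhurko \cite{CLP} proved that $\Delta+1$ colors suffice for bipartite graphings, and Greb\'ik and Pikhurko \cite{GP} proved this for all graphings. T\'oth \cite{Toth} showed that in the bipartite case the extra color can be made rare. FIID Schreier decorations were known for special families, such as Euclidean lattices \cite{BHT1}. Both problems are recorded as open even for regular trees \cite{Lyons,BHT2}. For finite graphs, the closest relatives of Theorem~\ref{thm:coloring} are Vizing's theorem that a $k$-degenerate graph with maximum degree $\Delta\ge2k$ is $\Delta$-edge-colorable \cite{Vizing}, and the theorem of Ferber and Jain on 1-factorizations of pseudorandom graphs \cite{FJ}.

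\medskip

The proof has two main ingredients. The first one lets us get away from the cycles of the graph.

\begin{theorem}\label{thm:forest}
For every $k\ge1$ there is $\rho_k>0$ such that every regular network $G$ with $\rho(G)\le\rho_k$ has a FIID $k$-regular spanning subforest.
\end{theorem}

FIID forests in non-amenable Cayley graphs go back to Gaboriau and Lyons \cite{GL}. Kun \cite{Kun} used the Local Lemma to find FIID spanning forests of large minimum degree, and regular ones whose edges are allowed to be short paths of $G$. We use his idea, but we need a subgraph of $G$ itself that is exactly regular. The second ingredient colors these forests.

\begin{theorem}\label{thm:tree}
For $k\ge3$, the $k$-regular tree has a FIID proper edge coloring with $k$ colors.
\end{theorem}

To prove Theorem~\ref{thm:coloring} we remove regular forests until the remaining graph has small degree. We know nothing else about this remainder, and it may have no FIID perfect matching. We show that each forest can absorb a part of it.

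\medskip

Thom \cite{Thom} proved that every finitely generated non-amenable group has Cayley graphs of arbitrarily small spectral radius. Also, $\|G\|\le2\sqrt{m\Delta}$ when all finite subgraphs have average degree at most $2m$; see \eqref{eq:norm}. So Theorems~\ref{thm:main} and~\ref{thm:coloring} have the following consequences.

\begin{corollary}
\begin{enumerate}[(i)]
\item Every finitely generated non-amenable group has a Cayley graph whose FIID edge chromatic number equals its degree.
\item Fix a proper minor-closed class of graphs, for example the planar graphs, and let $\Delta$ be large enough. Every network in the class with degrees at most $\Delta$ has a FIID proper edge coloring with $\Delta$ colors. If it is $\Delta$-regular and $\Delta$ is even, it has a FIID Schreier decoration.
\end{enumerate}
\end{corollary}

The known obstructions to these decorations in regular networks come from two-ended graphs. Bowen, Kun and Sabok \cite{BKS} proved that one-ended hyperfinite regular bipartite graphings have measurable perfect matchings, and asked whether they have measurable edge colorings with as many colors as their degree. Our last result answers this in the negative.

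\begin{theorem}\label{thm:examples}
\begin{enumerate}[(i)]
\item There is a one-ended, hyperfinite, $3$-regular bipartite network with no FIID proper edge coloring with $3$ colors.
\item There is a one-ended, hyperfinite, $4$-regular network that has a FIID balanced orientation but no FIID Schreier decoration.
\end{enumerate}
\end{theorem}

We do not obtain a complete classification. Our constants are very small, and the following remains open.

\begin{question}
Does every $2d$-regular network with $\rho(G)<1$ have a FIID Schreier decoration?
\end{question}

Section~\ref{sec:prelim} sets up notation and two tools. In Section~\ref{sec:rounding} we round fractional solutions and orient edges. We prove Theorem~\ref{thm:tree} in Section~\ref{sec:tree} and Theorem~\ref{thm:forest} in Section~\ref{sec:forest}. Section~\ref{sec:main} combines them to prove Theorems~\ref{thm:main} and~\ref{thm:coloring}. The examples are in Section~\ref{sec:examples}.

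\section{Networks, factors and the Local Lemma}\label{sec:prelim}

\subsection{Notation}

A \emph{network} is a random rooted connected graph $(G,o)$, possibly with marks on its vertices and edges, that satisfies the Mass Transport Principle \cite{AL}. Statements about networks hold almost surely. A function on the vertices or edges is \emph{determined by $G$} if its value is a Borel function of the isomorphism class of $G$ rooted at that vertex or edge. It is \emph{FIID} (over $G$) if it is determined by $(G,\omega)$, where $\omega$ consists of independent uniform $[0,1]$ labels on the vertices. The same terms apply to sets and subgraphs. We write $\E_G$ and $\Prob_G$ for averaging over the labels with $G$ fixed, and call $f$ \emph{centered} if $\E_Gf=0$.

We use three standard facts without comment.
\begin{itemize}
\item A label can be split into countably many. The labeled graph $(G,\omega)$ is again a network, and whatever is FIID over it is FIID over $G$. So we may \emph{enlarge} $G$ by labels that were already used.
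\item The root component of a spanning subgraph determined by $G$ is a network. So results on networks apply to such subgraphs.
\item After one enlargement, every bounded degree graph determined by $G$ has a finite proper vertex coloring and a maximal independent set determined by $G$ \cite{KST}. We can then also make a choice in each of its finite components.
\end{itemize}

For a vertex function $\varphi$ and an edge function $x$ put
\[
\int\varphi=\E\,\varphi(o),\qquad \int x=\frac12\,\E\sum_{e\ni o}x(e),\qquad
\partial x(v)=\sum_{e\ni v}x(e),\qquad \varphi^*(uv)=\varphi(u)+\varphi(v).
\]
The \emph{measure} of a set of vertices or edges is the integral of its indicator. Mass transport gives $\int\varphi\,\partial x=\int x\,\varphi^*$. A function on a subgraph is extended by zero.

Let $\dens(H)$ be the supremum of $|E(H[X])|/|X|$ over finite nonempty vertex sets $X$. If $H$ has maximum degree $\Delta$, then
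\begin{equation}\label{eq:norm}
\max\{\sqrt\Delta,\ 2\dens(H)\}\le\|H\|\le2\sqrt{\lceil\dens(H)\rceil\,\Delta}.
\end{equation}
For the upper bound, orient $H$ with outdegrees at most $\lceil\dens(H)\rceil$ and apply the Schur test. In particular, a forest has norm at most $2\sqrt\Delta$. The number of walks of length $\ell$ between two given vertices of $H$ is at most $\|H\|^\ell$.

\subsection{Correcting centered errors}

We call $H$ \emph{$\kappa$-expanding}, where $\kappa>0$, if $\sum_{e\in E(H)}f^*(e)^2\ge\kappa\sum_{v}f(v)^2$ for all $f\in\ell^2(V(H))$. This holds when the minimum degree of $H$ is at least $\|H\|+\kappa$. The next lemma is a relative form of the spectral gap of Bernoulli shifts used in \cite{LN}.

\begin{lemma}\label{lem:solve}
Let $H$ be a $\kappa$-expanding subgraph determined by $G$, and let $q$ be a bounded centered FIID function on $V(H)$. Then there is a centered FIID function $g$ on $E(H)$ with $\partial g=q$ and $\|g\|_\infty\le8\|q\|_\infty/\kappa$.
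\end{lemma}

\begin{proof}
Edge integrals are taken over $E(H)$. Let $h$ be a bounded centered FIID function on $V(H)$. With $G$ fixed, take the Hoeffding decomposition $h(v)=\sum_Sh_S(v)$. Here $S$ runs over the finite nonempty subsets of $V(G)$, the term $h_S(v)$ depends only on the labels in $S$, and terms with different $S$ are orthogonal. By mass transport,
\[
\int h^2=\E\sum_{S\ni o}\frac1{|S|}\sum_{v}\|h_S(v)\|_2^2,\qquad
\int (h^*)^2=\E\sum_{S\ni o}\frac1{|S|}\sum_{uv\in E(H)}\|h_S(u)+h_S(v)\|_2^2 .
\]
The expansion inequality also holds for Hilbert space valued functions, so $\int(h^*)^2\ge\kappa\int h^2$.

Now let $\varphi$ be an integrable FIID function on $V(H)$. Let $\varphi'$ be computed by the same rule from an independent copy of the labels, and put $\Phi=\varphi-\varphi'$. For $t>0$ the function $h_t=\one_{\Phi>t}-\one_{\Phi<-t}$ is centered by symmetry. Hence $\kappa\int|h_t|\le\int(h_t^*)^2\le2\int|h_t^*|$. Integrating over $t$ gives $\kappa\int|\Phi|\le2\int|\Phi^*|\le4\int|\varphi^*|$. Since $q$ is centered,
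\[
\Big|\int q\varphi\Big|\le\|q\|_\infty\int|\varphi-\E_G\varphi|\le\|q\|_\infty\int|\Phi|\le\frac{4\|q\|_\infty}{\kappa}\int|\varphi^*|.
\]
By the Hahn--Banach theorem there is $g$ with $\|g\|_\infty\le4\|q\|_\infty/\kappa$ and $\int g\varphi^*=\int q\varphi$ for all $\varphi$. This means that $\partial g=q$. Finally, replace $g$ by $g-\E_Gg$.
\end{proof}

\subsection{The Local Lemma}

Put independent, identically distributed variables with finite range on the edges of a subgraph determined by $G$. Let $\mathcal B$ be a family of \emph{bad events}, specified by an isomorphism invariant Borel rule. Each $B\in\mathcal B$ depends on a finite edge set $\dom B$. We write $p(B)$ for the probability of an event under the product measure.

\begin{lemma}\label{lem:LLL}
Suppose that $0<\eta\le1$ and that every edge $e$ satisfies
\[
\sum_{B\in\mathcal B:\ e\in\dom B}p(B)\exp(\eta|\dom B|)\le\eta/2 .
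\]
Then there is a FIID assignment that avoids all bad events. Conditionally on $G$, it has the following properties.
\begin{enumerate}[(a)]
\item An event $A$ that depends on $m$ edges has probability at most $p(A)\exp(\eta m)$.
\item The law of each variable is within $\eta$ of its original law in total variation.
\item The law of the assignment is invariant under each permutation of the range that preserves both $p$ and $\mathcal B$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is the Moser--Tardos theorem \cite{MT}, whose measurable version for countable families is developed in \cite{Kun,Ber}. Put $x_B=p(B)\exp(\eta|\dom B|)\le1/2$. The product of $1-x_B$ over the bad events that meet a given set of $m$ edges is at least $\exp(-\eta m)$. So the condition of the Local Lemma holds with the weights $x_B$.

Using extra labels, partition the finite edge sets into countably many classes of pairwise disjoint sets. Visit each class infinitely often, and at each visit resample those sets in the class that are domains of currently occurring bad events. Every witness tree of this process is finite, so the bounds for finite families apply. The expected number of resamplings of $B$ is at most $x_B/(1-x_B)\le2x_B$. Thus each variable is resampled at most $\eta$ times in expectation. This proves that the process converges to an assignment avoiding $\mathcal B$, and it proves (b). Part (a) is the witness tree bound of Haeupler, Saha and Srinivasan \cite{HSS}: the probability that $A$ ever occurs is at most $p(A)\prod(1-x_B)^{-1}$, with the product taken over the bad events that meet $\dom A$. Part (c) follows from the symmetry of the process.
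\end{proof}

\section{Rounding and orientation}\label{sec:rounding}

In this section we round fractional solutions without changing their conditional means. The control of the means will be used in Section~\ref{sec:main}.

\begin{proposition}\label{prop:round}
Let $H$ be a $\kappa$-expanding subgraph with no odd cycles, let $\delta>0$, and let $y\colon E(H)\to[\delta,1-\delta]$ be such that $\partial y$ is integer valued. Suppose that $H$ and $y$ are determined by $G$. Then there is a FIID function $x\colon E(H)\to\{0,1\}$ with $\partial x=\partial y$ and $\E_Gx=y$.
\end{proposition}

We may assume that $G$ has been enlarged once. Let $\Delta$ bound the degrees. We first prove an approximate version.

\begin{lemma}\label{lem:approx}
For all $J\ge1$ and $\alpha>0$ there is a FIID function $\xi\colon E(H)\to\{0,1\}$ such that $\|\E_G\xi-y\|_\infty\le2^{-J}$ and the set $\{\partial\xi\ne\partial y\}$ has measure at most $\alpha$.
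\end{lemma}

\begin{proof}
Let $f=2^Jy-\lfloor2^Jy\rfloor$. Then $b=\partial f$ is integer valued. Fix $n$. By repeated augmentation as in \cite{EL}, there is $\zeta\colon E(H)\to\{0,1\}$, determined by $G$, with $\partial\zeta\le b$ and with no augmenting path of length at most $n$. Here an augmenting path joins two \emph{deficient} vertices, where $\partial\zeta<b$, and its edges have $\zeta$-values $0,1,0,\dots,0$. The augmentations stabilize, because each vertex is an endpoint of at most $\Delta$ of them.

Let $d_0(v)$ and $d_1(v)$ be the least even and the least odd length of a walk from a deficient vertex to $v$ with $\zeta$-values $0,1,0,\dots$. Since $H$ has no odd cycles, $d_1>n$ on deficient vertices. Put $\varphi=(n-d_0)_+-(n-d_1)_+$. Then $\varphi=n$ on deficient vertices, $\varphi^*\le2$ where $\zeta=0$, and $\varphi^*\ge-2$ where $\zeta=1$. Therefore
\[
n\int(b-\partial\zeta)=\int(f-\zeta)\varphi^*\le\Delta .
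\]
So for large $n$ the function $2^{-J}(\lfloor2^Jy\rfloor+\zeta)$ has the same $\partial$ as $y$ outside a set of measure $\alpha/2$. It takes values in $[0,1]$ and is within $2^{-J}$ of $y$.

We remove its binary digits in the order $j=J,\dots,1$. At step $j$, consider the edges whose value is an odd multiple of $2^{-j}$. Pair them up at each vertex, leaving at most one unpaired. Then mark each vertex independently with probability $\alpha/(2J)$ and dissolve the pairs at marked vertices. The remaining pairs link the edges into finite trails, and the closed ones have even length. Along each trail add $2^{-j}$ and $-2^{-j}$ alternately, starting with a fair random sign. This preserves the conditional mean. It also preserves $\partial$ at each unmarked vertex where $\partial$ is an integer. The final function is $\xi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:round}]
It suffices to find, for each $\eps>0$, a FIID function $y'$ with values in a compact subinterval of $(0,1)$ such that $\partial y'=\partial y$, $\E_Gy'=y$ and $\int y'(1-y')\le\eps$. Indeed, we can then enlarge $G$ and repeat with $\eps\to0$. This gives a bounded martingale, and its limit is $x$.

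Fix a small $\tau>0$, then large $r$ and $J$, and take $\xi$ from Lemma~\ref{lem:approx}. Let $U$ be the set of edges at vertices where $\partial\xi\ne\partial y$. With distances taken in the line graph of $H$, define
\begin{gather*}
\psi=\min\{1,\dist(\cdot,U)/r\},\qquad m=\E_G[\psi(\xi-y)],\qquad W=\{|m|>2^{1-J}\},\\
\chi=\min\{1,\dist(\cdot,W)/r\},\qquad z=\chi\big(\psi(\xi-y)-m\big).
\end{gather*}
Since $\chi$ is determined by $G$, the function $z$ is centered. Also $|\chi m|\le2^{1-J}$. On the edges at any one vertex $\chi\psi$ varies by at most $2/r$, and it vanishes if $\partial\xi\ne\partial y$ at that vertex. Hence $\|\partial z\|_\infty\le\Delta(2/r+2^{1-J})$. Lemma~\ref{lem:solve} gives a centered $g$ with $\partial g=\partial z$. If $r$ and $J$ are large, then $\|g\|_\infty+2^{1-J}\le\tau\delta/2$. Put
\[
y'=y+(1-\tau)(z-g).
\]
Then $\partial y'=\partial y$ and $\E_Gy'=y$. The function $y+(1-\tau)\chi\psi(\xi-y)$ is a convex combination of $y$ and $\xi$ in which $y$ has weight at least $\tau$. So $y'$ takes values in $[\tau\delta/2,1-\tau\delta/2]$. Outside the $r$-neighborhoods of $U$ and $W$ we have $|y'-\xi|\le2\tau$. The measures of these neighborhoods tend to $0$ with $\alpha$, for $W$ by Markov's inequality. This finishes the proof.
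\end{proof}

An orientation is \emph{balanced} if the indegree of each vertex equals its outdegree.

\begin{lemma}\label{lem:orient}
A $2d$-regular network with $\rho(G)\le1/2$ has a FIID balanced orientation.
\end{lemma}

\begin{proof}
Subdivide every edge once. The resulting network $H$ has no odd cycles. For an edge $e=uv$ of $G$, the quantity $(f(u)+f(e))^2+(f(v)+f(e))^2$ is at least $(f(u)-f(v))^2/2$ and at least $f(e)^2/2-f(u)^2$. Moreover, $\sum_{uv}(f(u)-f(v))^2\ge d\sum_{v\in V(G)}f(v)^2$. It follows that $H$ is $\kappa$-expanding for some $\kappa>0$. Apply Proposition~\ref{prop:round} to $y=1/2$. Each edge of $G$ then selects one of its endpoints, and each vertex is selected $d$ times.
\end{proof}

\section{Coloring regular trees}\label{sec:tree}

Let $T_k$ be the $k$-regular tree. For $k\ge3$, Proposition~\ref{prop:round} with $y=1/k$ gives a FIID perfect matching, a result of \cite{LN}. Removing matchings reduces Theorem~\ref{thm:tree} to $k=3$.

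We consider FIID partial proper edge colorings of $T_3$ with colors $a,b,c$. A vertex \emph{misses} a color if none of its edges has that color. An \emph{$ab$-chain} is a component, possibly a single vertex, of the spanning subgraph formed by the edges colored $a$ or $b$. To \emph{flip} it is to exchange its two colors. The \emph{cost} of a recoloring is the measure of the set of edges that change.

Flipping a chain to color one more edge is too expensive: if the uncolored edges have measure $\eps$, the chains can have length about $1/\eps$. Instead we slide three uncolored edges along their chains until they are close to each other, and then color one of them.

\begin{lemma}\label{lem:improve}
There are $\eps_0,C>0$ with the following property. Suppose that the uncolored edges have measure $\eps\in(0,\eps_0]$, and put $\Lambda=\log(1/\eps)$. Then for some $\theta\in[\Lambda^{-C},1/2]$ there is a FIID recoloring of cost at most $C\theta\Lambda^{-2}$ after which the uncolored edges have measure at most $(1-\theta)\eps$.
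\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Give a FIID perfect matching the color $c$. Delete a sparse random set of edges from the remaining lines, and color the resulting finite paths alternately with $a$ and $b$. In this way we can start with $\eps\le\eps_0$. Now iterate Lemma~\ref{lem:improve}, stopping if no uncolored edges remain. A step increases $\Lambda$ by at least $\theta\ge\Lambda^{-C}$, so $\eps\to0$. It decreases $1/\Lambda$ by at least $\theta/(2\Lambda^2)$, so the costs are summable. By the Borel--Cantelli lemma the colorings converge to a proper coloring of all edges.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:improve}]
Put $\sigma=\Lambda^{-2}$ and $t=\lfloor\sigma/\eps\rfloor$. All estimates below hold when $\eps_0$ is small enough. First uncolor each edge independently with probability $\eps^2$. This costs at most $2\eps^2$ and makes all chains finite.

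\smallskip
\emph{Segments.} For each uncolored edge there is a pair of colors such that both endpoints miss at least one color of the pair. After renaming the colors, the pair $\{a,b\}$ works for a set of measure at least $\eps/3$. The endpoints of these edges are ends of $ab$-chains, and each edge shares a chain with at most $10$ others. So there is a subset $I$ of measure at least $\eps/33$ for which the $ab$-chains at all the endpoints are distinct. For $e\in I$ write $e=uv$ in some order, and let $Q_e$ be the $ab$-chain at $v$.

Call $e$ \emph{short} if both endpoints miss $a$, or both miss $b$, or $Q_e$ has length at most $t$. We can color all short edges at once, flipping $Q_e$ where necessary. If they have measure at least $\eps/66$, this proves the lemma with $\theta=1/100$.

So assume that the other edges of $I$ have measure at least $\eps/66$. For such an edge $e=e_0=uv$, let $e_i=w_{i-1}w_i$, $1\le i\le t$, be the first $t$ edges of $Q_e$, where $w_0=v$. The path $e_0,\dots,e_t$ is a \emph{segment}. The segments are pairwise vertex-disjoint. To \emph{slide to $e_i$} is to give $e_j$ the color of $e_{j+1}$ for all $j<i$ and to uncolor $e_i$. This keeps the coloring proper.

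For $1\le i\le t$, put $w_i$ in $R^a$ or in $R^b$ according to the color of $e_i$. After sliding to $e_i$ or to $e_{i+1}$, the vertex $w_i$ misses $a$ if $w_i\in R^a$ and misses $b$ if $w_i\in R^b$. Call $e_2,\dots,e_t$ \emph{inner} edges. Each of them joins $R^a$ to $R^b$, and their total measure is between $\sigma/100$ and $2\sigma$.

\smallskip
\emph{Links.} A vertex is \emph{full} if its three edges are colored. The other vertices have measure at most $3\eps$. A \emph{link} is a path through full vertices whose edges alternate between the color $c$ and other colors, and whose first and last edges have color $c$. We claim that there is $k=O(\log\Lambda)$ such that every FIID vertex set $S$ of measure at least $\sigma/1000$ contains both ends of some link of length at most $k$.

We follow \cite{LN}. It is proved there that the neighborhood of a FIID set of measure $\beta$ has measure at least $\beta/(\beta+\rho^2(1-\beta))$, where $\rho^2=8/9$ for $T_3$. For $\beta\le2/3$ this is at least $27\beta/26$. Let $S_i$ be the set of ends of walks that start in $S$, stay on full vertices, have even length at most $2i$, and use colors that are alternately $c$ and not $c$, beginning with $c$. Let $S_i'$ be the set of full vertices joined to $S_i$ by an edge of color $c$. Its measure is at least that of $S_i$ minus $3\eps$, and its full neighbors lie in $S_{i+1}$. So the measure of $S_i$ grows by a factor of at least $1.02$ until it exceeds $0.6$. Then $S_i$ meets $S_i'$, and two of the walks join through an edge of color $c$. The resulting walk does not backtrack, so it is a link. This proves the claim.

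Apply the claim to the set of vertices of $R^a$ that are not joined to $R^a$ by a link of length at most $k$, and likewise for $R^b$. Both sets have measure less than $\sigma/1000$. Hence for a set of inner edges $f=xy$ of measure at least $\sigma/200$, where $x\in R^a$ and $y\in R^b$, we can choose such a link $P_a$ from $x$ to some $x'\in R^a$ and such a link $P_b$ from $y$ to some $y'\in R^b$. We call the path $P=P_a\cup f\cup P_b$ a \emph{pattern}. The measure of a set of patterns is the measure of their edges $f$.

Call the components of the tree with the edges of color $c$ deleted \emph{lines}. Since there are no cycles, $f$, $x'$, $y'$ and the edges of $P_a\cup P_b$ not colored $c$ all lie in different lines. In particular, $f$, $x'$ and $y'$ lie on three different segments. The \emph{support} of $P$ is the union of $P$ and these segments.

\smallskip
\emph{Opening patterns.} Put
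\[
M=3^{k+2},\qquad \theta_0=\frac1{100kM},\qquad \eta=\theta_0\sigma,\qquad \lambda=\theta_0/t .
\]
Each vertex lies on at most $M$ patterns. Flip each $ab$-chain independently with probability $\eta$. The pattern $P$ is \emph{open} if $P_a$ now uses only the colors $a$ and $c$, $P_b$ uses only $b$ and $c$, and none of the six chains at the ends of the uncolored edges of its three segments was flipped. These conditions concern distinct chains. So $P$ is open with probability $\pi_P\ge\eta^{2k+6}=\exp(-O(\log^2\Lambda))$. On the other hand, $t=\exp((1-o(1))\Lambda)$.

An open pattern lets us color one more edge, with all changes inside its support. Slide the three uncolored edges so that $f$ is uncolored, $x'$ misses $a$ and $y'$ misses $b$. Now $P_a$ is a whole $ac$-chain and $P_b$ is a whole $bc$-chain. Flip both of them. Then $x$ and $y$ miss $c$, and we give $f$ the color $c$.

\smallskip
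\emph{Selecting disjoint patterns.} Select each open pattern $P$ independently with probability $\lambda/\pi_P\le1$. Overall, each pattern is selected with probability $\lambda$. Fix $P$. Its support has at most $4t$ vertices and meets at most $2k+5$ segments. So it meets the supports of at most $10ktM$ other patterns $P'$. We bound the probability that $P'$ is selected, given that $P$ is.

For the at most $(2k+2)M$ patterns $P'$ that meet the path $P$ itself, this probability is at most $\lambda/\pi_{P'}$. Now let $P$ and $P'$ be disjoint. At most one line meets both, because such a line contains the path joining them. As the supports meet, there is such a line, and it contains a segment of one of the two patterns. The only condition that this pattern imposes on the line is that two chains are not flipped, which has probability at least $1/4$. So both patterns are open with probability at most $4\pi_P\pi_{P'}$, and the conditional probability is at most $4\lambda$. Summing these bounds gives
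\[
40ktM\lambda+(2k+2)M\lambda\eta^{-2k-6}\le1/2 .
\]
Therefore the selected patterns whose support meets no other selected support have measure at least $\lambda\sigma/400\ge\theta_0\eps/400$. Their measure is at most $2\lambda\sigma$. Use each of them to color one more edge. The total cost is at most $2\eps^2+3\eta/2+4t\cdot2\lambda\sigma\le10\theta_0\sigma$, and the uncolored edges now have measure at most $\eps+2\eps^2-\theta_0\eps/400$. Since $\theta_0\ge\Lambda^{-O(1)}$, the lemma holds with $\theta=\theta_0/500$.
\end{proof}

\section{Regular subforests}\label{sec:forest}

In this section we prove Theorem~\ref{thm:forest}. We first construct a nearly regular random forest. We then show that two independent copies of it contain a forest that carries an exact fractional perfect matching.

\subsection{Nearly regular forests}

We reduce the degree by repeated halving. The use of the Local Lemma to control all connected sets at once comes from Bilu and Linial \cite{BL}; see also \cite{BFK}.

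\begin{lemma}\label{lem:thin}
Let $N$ be larger than an absolute constant, and let $H$ be a $D$-regular spanning subgraph determined by $G$, where $D\ge N$. Let $s=2^{-j}D$ lie in $[N,2N)$. There is a FIID spanning subgraph $H'\subseteq H$ such that
\begin{enumerate}[(a)]
\item all degrees of $H'$ are within $8s^{2/3}$ of $s$;
\item $\dens(H')\le(s/D)\dens(H)+8s^{2/3}$;
\item $\Prob_G[e\in H']=s/D$ for each $e\in E(H)$;
\item $\Prob_G[S\subseteq H']\le(2s/D)^{|S|}$ for each finite edge set $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
We halve $j$ times. Before step $i=0,\dots,j-1$ the degrees are at most $2D_i$, where $D_i=2^{-i}D$. Keep each edge with probability $1/2$. It is bad if the number of kept edges at a vertex differs from its mean by more than $D_i^{2/3}$. It is also bad if the number of kept edges inside a connected set of $n\ge2$ vertices differs from its mean by more than $nD_i^{2/3}$.

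Count the first kind of event as having $n=1$. An event then depends on at most $2nD_i$ edges, and by Hoeffding's inequality its probability is at most $2\exp(-nD_i^{1/3})$. A vertex lies in at most $(8D_i)^n$ connected sets of size $n$. So Lemma~\ref{lem:LLL} applies with $\eta=1/D_i$. The errors in (a) and (b) add up to at most $\sum_{i<j}2^{i+1-j}D_i^{2/3}\le8s^{2/3}$. Part (c) follows from Lemma~\ref{lem:LLL}(c). Part (d) follows from Lemma~\ref{lem:LLL}(a), since $\sum_{i<j}1/D_i\le1/N$.
\end{proof}

\begin{lemma}\label{lem:near}
Fix $\eps\in(0,1)$, let $N$ be large enough, and put $K=\lfloor N^{1/10}\rfloor$. Every $D$-regular network with $\rho(G)\le1/N$ has a FIID spanning forest $F$ such that
\begin{enumerate}[(a)]
\item all degrees of $F$ lie between $(1-\eps)K$ and $(1+\eps)K$;
\item $\pi(e):=\Prob_G[e\in F]$ lies between $(1-\eps)K/D$ and $(1+\eps)K/D$;
\item $\Prob_G[S\subseteq F]\le(3K/D)^{|S|}$ for each finite edge set $S$.
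\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:norm} we have $D\ge N^2$. Apply Lemma~\ref{lem:thin} to $H=G$. Then $\dens(H')\le1+8s^{2/3}$, so $\|H'\|\le9s^{5/6}$. Keep each edge of $H'$ with probability $p=K/s$. It is bad if a vertex violates (a), or if all edges of a cycle are kept. Take $\eta=1/s$. A vertex event depends on at most $2s$ edges, and its probability is exponentially small in $K$. The cycles through a given edge contribute at most
\[
\sum_{\ell\ge3}(9s^{5/6})^{\ell-1}p^\ell\exp(\ell/s)=O(K^3s^{-4/3})=o(1/s)
\]
to the sum in Lemma~\ref{lem:LLL}. So that lemma applies, and it gives (a). Since $\eta=p/K$, parts (b) and (c) follow by combining Lemma~\ref{lem:LLL}(b),(a) with Lemma~\ref{lem:thin}(c),(d).
\end{proof}

\subsection{Exact regularity}

Fix a small absolute constant $\eps$, and take $K\ge\max\{1/\eps,6k\}$ as in Lemma~\ref{lem:near}. Let $G$ be $D$-regular with $\rho(G)\le\rho$, where $\rho$ is small in terms of $K$. In this subsection the constants implied by $O(\cdot)$ are absolute, and the bounds are uniform.

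Construct $F_1$ and $F_2$ by Lemma~\ref{lem:near} from independent labels $\omega_1$ and $\omega_2$. Both forests are $(K/2)$-expanding. Put $w_i=\one_{F_i}/(D\pi)$. Then $\E_Gw_i=1/D$ and $\partial w_i=1+O(\eps)$, and $w_i=(1+O(\eps))/K$ on $F_i$.

Lemma~\ref{lem:solve} does not apply directly to these forests, because they depend on the labels. Independence gets around this. The argument is in the spirit of Chifan and Ioana \cite{CI}.

\begin{lemma}\label{lem:two}
Every bounded centered FIID vertex function $q$ can be written as $\partial g_1+\partial g_2$, where $g_i$ is a FIID function on $F_i$ and $\|g_i\|_\infty\le32\|q\|_\infty/K$.
\end{lemma}

\begin{proof}
Let $q_1=\E_{(G,\omega_1)}q$. The function $q-q_1$ is centered over the network $(G,\omega_1)$, which determines $F_1$. The function $q_1$ is centered over $(G,\omega_2)$, which determines $F_2$. Apply Lemma~\ref{lem:solve} to each of them.
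\end{proof}

Let $\Omega=F_1\cup F_2$, and let $Y$ be the set of vertices that lie on cycles of $\Omega$. Let $Z$ be the set of edges of $F_2$ that lie on cycles of $\Omega$. Then $F_1\cup(F_2\setminus Z)$ is a forest, since a cycle in it would be contained in $F_1$. Call an edge of $\Omega$ \emph{exceptional} if it has an endpoint in $Y$.

\begin{lemma}\label{lem:exc}
Each edge $e$ satisfies $\Prob_G[e\text{ is exceptional}]\le\eps K/D$. The exceptional edges form finite components.
\end{lemma}

\begin{proof}
A given set of $m$ edges lies in $\Omega$ with probability at most $(6K/D)^m$. So $e$ is exceptional with probability at most
\[
\frac{6K}{D}\sum_{\ell\ge3}\Big((6\rho K)^{\ell-1}+2(6\rho K)^\ell\Big),
\]
where the two terms count cycles through $e$ and other cycles through an endpoint of $e$. This is at most $\eps K/D$ for small $\rho$.

Call the components formed by the edges on cycles of $\Omega$ \emph{blocks}. Any two vertices of a block, possibly equal, lie on a nontrivial closed trail in it. The expected number of closed trails of length $\ell$ in $\Omega$ that start at a given vertex is at most $(6\rho K)^\ell$. So all blocks are finite.

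Suppose that there is an infinite path of exceptional edges. It never returns to a block after leaving it, and it has one or two edges between consecutive blocks. So for every $n$, its first vertex in $Y$ starts a chain of $n$ edge-disjoint pieces. Each piece is a closed trail together with a walk of length one or two from a vertex of this trail to the start of the next piece. The expected number of such chains from a given vertex is at most
\[
\Big((6K+36K^2)\sum_{\ell\ge3}\ell(6\rho K)^\ell\Big)^n .
\]
For small $\rho$ this tends to $0$, so almost surely there is no such path.
\end{proof}

Next we move weight off the edges of $Z$.

\begin{lemma}\label{lem:reroute}
Let $g$ be a bounded FIID function on $F_2$. There are FIID functions $g_i$ on $F_i$ such that
\[
\partial(g\one_Z)=\partial g_1+\partial g_2,\qquad \|g_1\|_\infty=O(\|g\|_\infty),\qquad \|g_2\|_\infty=O(\eps\|g\|_\infty).
\]
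\end{lemma}

\begin{proof}
We may assume that $\|g\|_\infty\le1/K$. Then $q=\partial(g\one_Z)$ is supported on $Y$, and $|q|\le2$. The exceptional edges of $F_1$ form finite trees. Choose a root in each of them. A vertex of $Y$ has all its $F_1$-edges in its tree, so it has at least $K/2$ children.

Define $h$ on these trees from the roots outwards. At $v\in Y$, give the edges to the children the common value that makes $\partial h(v)=q(v)$. At $v\notin Y$, give them the value $0$. By induction $|h|\le8/K$. Each vertex has at most one parent, so $q'=q-\partial h$ satisfies $|q'|\le8/K$.

We have $\E_Gq'=\partial u$, where $u=\E_G(g\one_Z-h)$. The function $g\one_Z-h$ is supported on exceptional edges, so Lemma~\ref{lem:exc} gives $|u|\le9\eps/D$. The function $\hat u=Duw_1$ on $F_1$ has conditional mean $u$ and is $O(\eps/K)$. Hence $q'-\partial\hat u$ is centered and is $O(\eps)$. Apply Lemma~\ref{lem:two} to it, and add $h+\hat u$ to the resulting function on $F_1$.
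\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forest}]
Put $\tau=\sqrt\eps$. The function $1-\partial((1-\tau)w_1+\tau w_2)$ is centered and is $O(\eps)$. By Lemma~\ref{lem:two} there are functions $a_0$ on $F_1$ and $b_0$ on $F_2$ with
\[
\partial(a_0+b_0)=1,\qquad a_0=\frac{1-\tau+O(\eps)}K,\qquad b_0=\frac{\tau+O(\eps)}K .
\]
Use Lemma~\ref{lem:reroute} repeatedly to write $\partial(b_n\one_Z)=\partial a_{n+1}+\partial b_{n+1}$. If $\eps$ is small, the norms decay geometrically, with $\sum_{n\ge1}\|a_n\|_\infty=O(\tau/K)$ and $\sum_{n\ge1}\|b_n\|_\infty=O(\eps/K)$. Therefore
\[
x=\sum_{n\ge0}\big(a_n+b_n\one_{F_2\setminus Z}\big)
\]
satisfies $\partial x=1$. It is supported on the forest $F=F_1\cup(F_2\setminus Z)$, where its values lie in $[\tau/(2K),3/K]$. The degrees of $F$ lie between $K/2$ and $4K$, so $F$ is expanding. Enlarge $G$ so that it determines $F$ and $x$. Proposition~\ref{prop:round}, applied to $y=kx$, gives a $k$-regular spanning subgraph of $F$.
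\end{proof}

\section{Proof of the main theorems}\label{sec:main}

\subsection{Absorbing a regular graph into a forest}

We need a variant of Lemma~\ref{lem:solve} in which some edges are unavailable.

\begin{lemma}\label{lem:avoid}
Let $F$ be a $K$-regular spanning forest determined by $G$, where $K\ge16$. Let $F'$ be a FIID subgraph of $F$ with vertex set $U$. Suppose that $\Prob_G[e\notin F']\le1/100$ for each $e\in F$, and that each vertex of $U$ has at most $K/100$ edges in $F\setminus F'$.

Let $q$ be a FIID function on $U$ with $|q|\le\gamma$. Suppose that $\E_Gq=\partial u$, where $u$ is a function on $F$ determined by $G$ and $|u|\le\gamma/K$. Then $q=\partial g$ for a FIID function $g$ on $F'$ with $|g|\le66\gamma/K$.
\end{lemma}

\begin{proof}
The forest $F$ is $(K/2)$-expanding. Apply Lemma~\ref{lem:solve} to $q-\E_Gq$ and add $u$. This gives $g_0$ on $F$ with $\partial g_0=q$ and $|g_0|\le33\gamma/K$. Consider the error
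\[
q_1=q-\partial(g_0\one_{F'})=\partial(g_0\one_{F\setminus F'}).
\]
The first expression shows that $q_1$ vanishes outside $U$. The second shows that $q_1$ satisfies the hypotheses with $\gamma/2$ in place of $\gamma$ and with $\E_G(g_0\one_{F\setminus F'})$ in place of $u$. Iterate, and sum the restrictions to $F'$.
\end{proof}

\begin{proposition}\label{prop:absorb}
There is an absolute constant $K\ge3$ with the following property. Let $F$ and $R$ be edge-disjoint spanning subgraphs determined by $G$. Suppose that $F$ is a $K$-regular forest and that $R$ is $r$-regular, where $r\ge1$. Then $F\cup R$ has a FIID decomposition into perfect matchings and a regular spanning subgraph of degree less than $r$.
\end{proposition}

\begin{proof}
Put $\eps=1/400$. Choose a large $N$, put $t=\lceil300N^2/\eps\rceil$, and then choose a large $K\ge2t/\eps$.

If $r<N$, let $Z=R$ and $s=r$. Otherwise let $Z\subseteq R$ and $s\in[N,2N)$ be given by Lemma~\ref{lem:thin}. In both cases $\E_G\deg_Z=s$, and the degrees of $Z$ are at most $3N$. We will cover $Z$ by $t$ perfect matchings of $F\cup Z$.

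\smallskip
\emph{Splitting $Z$.} Color the edges of $Z$ uniformly with $t$ colors. It is bad if two adjacent edges have the same color. For a vertex $v$ and a color $i$, it is also bad if color $i$ appears at least $\eps K/2$ times among the at most $3NK$ edges of $Z$ at the $F$-neighbors of $v$. Take $\eta=\eps/(6N)$. In the sum in Lemma~\ref{lem:LLL}, the first kind of event contributes at most $12N/t\le\eta/4$. The second kind contributes at most
\[
2Kt\Big(\frac{18N}{\eps t}\Big)^{\eps K/2}\exp(\eps K/2),
\]
which is at most $\eta/4$ for large $K$. So $Z$ splits into matchings $Z_1,\dots,Z_t$, each of which covers at most $\eps K$ of the $F$-neighbors of any vertex. By Lemma~\ref{lem:LLL}(c), each vertex is covered by $Z_i$ with $\Prob_G$-probability exactly $s/t$.

\smallskip
\emph{Completing the matchings.} We extend the $Z_i$ one by one to disjoint perfect matchings $M_i\subseteq Z_i\cup F$, with $\Prob_G[e\in M_i]\le2/K$ for all $e\in F$. At step $i$, let $U$ be the set of vertices not covered by $Z_i$. Let $F'$ be the subgraph of $F$ induced on $U$, with the edges of $M_1,\dots,M_{i-1}$ removed. Each vertex of $U$ has lost at most $\eps K+t\le2\eps K$ edges, and $\Prob_G[e\notin F']\le2s/t+2t/K\le2\eps$. Put
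\[
q=\one_U-\frac{\partial\one_{F'}}K,\qquad u(e)=\frac{\Prob_G[e\notin F']-s/t}{K}\quad(e\in F).
\]
Then $\E_Gq=\partial u$, and Lemma~\ref{lem:avoid} applies with $\gamma=2\eps$. With the resulting $g$, the function $y=\one_{F'}/K+g$ satisfies $\partial y=\one_U$ and takes values in $[1/(2K),2/K]$ on $F'$. The forest $F'$ is expanding. So Proposition~\ref{prop:round}, applied over the enlarged network, gives a perfect matching of $F'$ with conditional mean $y$. Its union with $Z_i$ is $M_i$.

\smallskip
\emph{Restoring regularity.} Now let $F'=F\setminus\bigcup_iM_i$. Its degree at $v$ is $K-t+\deg_Z(v)$. If $r<N$, then $Z=R$ and $F'$ is a regular forest, so Theorem~\ref{thm:tree} finishes the proof.

Otherwise put $s'=\lfloor s/2\rfloor$, $b=\deg_Z-s'$ and $\beta=s-s'$. Then $\E_Gb=\beta$, and $|b-\beta|\le8s^{2/3}\le\eps\beta$ for large $N$. Lemma~\ref{lem:avoid} applies with $U=V(G)$, $\gamma=2\eps\beta$ and
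\[
q=b-\frac{\beta\,\partial\one_{F'}}K,\qquad u(e)=\frac{\beta\,\Prob_G[e\notin F']}K .
\]
It gives a function $y$ on $F'$ with $\partial y=b$ and with values in $[\beta/(2K),2\beta/K]\subset(0,1)$. Proposition~\ref{prop:round} turns $y$ into a subgraph $Q\subseteq F'$ with $\deg_Q=b$. The forest $F'\setminus Q$ is regular of degree $K-t+s'\ge3$, so it splits into perfect matchings by Theorem~\ref{thm:tree}. The edges that remain form $(R\setminus Z)\cup Q$, which is regular of degree $r-s'<r$.
\end{proof}

\subsection{Edge colorings and Schreier decorations}

\begin{proof}[Proof of Theorem~\ref{thm:coloring}]
Take $K$ from Proposition~\ref{prop:absorb} and $\rho_K$ from Theorem~\ref{thm:forest}, and put $c_1=\rho_K/(K+1)$.

First let $G$ be $\Delta$-regular with $\|G\|\le c_1\Delta$. Every $r$-regular spanning subgraph with $r\ge\Delta/(K+1)$ has spectral radius at most $\rho_K$. So we can remove $K$-regular spanning forests until the remaining graph has degree $r<\Delta/(K+1)$. By then we have removed $(\Delta-r)/K>r$ forests. Apply Proposition~\ref{prop:absorb} at most $r$ times, each time with a new forest, until the remaining graph has no edges. Split the unused forests into perfect matchings by Theorem~\ref{thm:tree}. This decomposes $G$ into $\Delta$ FIID perfect matchings.

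Now suppose that $G$ is not almost surely $\Delta$-regular, and that $\|G\|\le c_0\Delta$. Let $\mu^*$ be the law of $(G,o)$ biased by $\Delta-\deg(o)$. Join each vertex $v$ by $\Delta-\deg(v)$ new edges to the roots of independent samples of $\mu^*$. Fill up the degrees in these samples in the same way, and continue indefinitely. The resulting graph $\widetilde G$ is $\Delta$-regular. It is involution invariant, and hence unimodular \cite{AL}. Indeed, invariance at the old edges is inherited from $G$, and the two sides of a new edge are independent and have the same law.

The new edges form a forest, so $\|\widetilde G\|\le c_0\Delta+2\sqrt\Delta$. We may assume that $G$ has edges with positive probability. Then $\Delta\ge1/c_0$, so $\|\widetilde G\|\le(c_0+2\sqrt{c_0})\Delta$. This is at most $c_1\Delta$ for small $c_0$, and then $\widetilde G$ has a FIID proper edge coloring with $\Delta$ colors. The label of a vertex of $G$ can be used to generate all the branches attached to it, together with their labels. So the restriction of the coloring to $G$ is FIID over $G$.
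\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\rho_0=\min\{c_0,1\}/2$. We use the reduction from \cite{Toth}. Take a FIID balanced orientation from Lemma~\ref{lem:orient}. Replace each vertex $v$ by two copies $v^+$ and $v^-$, and each edge directed from $u$ to $v$ by the edge $u^+v^-$. The new graph $H$ is $d$-regular and $\|H\|\le\|G\|\le c_0d$. The component of a uniformly chosen copy of $o$ is a network. By Theorem~\ref{thm:coloring}, $H$ has a FIID proper edge coloring with $d$ colors. In $G$, each color then leaves and enters each vertex exactly once.
\end{proof}

\section{One-ended networks}\label{sec:examples}

Let $T$ be the binary canopy tree. Its leaves have height $0$, each vertex of height $n\ge1$ has two children of height $n-1$, and every vertex has a parent. With a root of height $n$ chosen with probability $2^{-n-1}$, it is a one-ended network. Both examples come from $T$ by bounded local replacements, so they are unimodular for a suitable law of the root. They are hyperfinite, because deleting the small proportion of vertices above a large height leaves finite components.

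\begin{proof}[Proof of Theorem~\ref{thm:examples}(i)]
Take three copies of $T$, numbered $1,2,3$. For each leaf of $T$ add two new vertices, and join both of them to the three copies of that leaf. The resulting graph $G$ is $3$-regular and one-ended. The parity of the height gives a bipartition.

Consider a proper edge coloring with three colors. We claim that the three copies of each edge of $T$ have different colors. Each color appears three times at the copies of a vertex $v$ of $T$. Two of these appearances are on edges to the new vertices if $v$ is a leaf. Otherwise, by induction on the height, two are on copies of the edges to the children of $v$. So exactly one is on a copy of the edge to the parent, which proves the claim.

Each edge of $T$ thus defines a permutation of $\{1,2,3\}$. The three permutations at a vertex of degree three are the rows of a Latin square of order three. Such rows are cyclic shifts of each other, so they have the same sign. Hence all edges of $T$ have the same sign.

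If the coloring is FIID, this sign is a function of the labels that is invariant under $\operatorname{Aut}(T)$, acting on all three copies at once. That group can move any finite vertex set off itself, so it acts ergodically on the labels. Thus the sign is almost surely constant. But exchanging copies $1$ and $2$ is an automorphism of $G$ that reverses the sign, a contradiction.
\end{proof}

The Bernoulli graphing of this network is therefore a one-ended, hyperfinite, $3$-regular bipartite graphing with no measurable proper edge coloring with three colors.

\begin{proof}[Proof of Theorem~\ref{thm:examples}(ii)]
At each non-leaf vertex of $T$, subdivide one of the two edges to its children once. The resulting network $T'$ has no FIID proper vertex coloring with two colors. Suppose that $f$ is one. Choose $n$ and a rule $f_n$, depending only on the labeled $n$-ball, that differs from $f$ with probability at most $1/10$.

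Fix a large $m$. The two subtrees rooted at the children of a vertex of height $m+1$ are isomorphic. The isomorphism pairs each vertex $v$ in them with a vertex $v'$ at odd distance, and this pairing preserves the measure. Outside a set of measure at most $1/10$, the vertex $v'$ is defined and the $n$-balls of $v$ and $v'$ are disjoint and isomorphic. In that case $f_n(v)$ and $f_n(v')$ are independent and identically distributed given $T'$, so they differ with probability at most $1/2$. But $f(v)\ne f(v')$ always holds. This gives $1\le1/10+1/2+2/10$, a contradiction.

Now form a $4$-regular multigraph whose vertices are the edges of $T'$. For each vertex $x$ of $T'$, join the edges at $x$ into a cycle $C_x$ of length $\deg(x)\in\{1,2,3\}$. To make the graph simple, replace each edge by a copy of $K_5$ minus an edge, and join the two vertices of degree three in this copy to the two ends of the replaced edge. The resulting network $G$ is one-ended and $4$-regular. The cycles $C_x$, with their inserted copies, partition its edges into finite Eulerian graphs. So $G$ has a FIID balanced orientation.

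One color of a Schreier decoration forms a $2$-regular spanning subgraph, and this subgraph contains an even number of the edges leaving any finite set. Applying this to the inserted copies, we get a $2$-regular spanning subgraph of the multigraph. If $x$ is a child of $y$ in $T'$, the two half-edges of $C_x$ at the vertex $xy$ cut off a finite part of $G$. So the subgraph contains either both of them or both half-edges of $C_y$ at $xy$. It follows that the subgraph is a union of cycles $C_x$, and that it contains exactly one of $C_x$ and $C_y$ whenever $x$ and $y$ are adjacent. A FIID Schreier decoration of $G$ would thus give a FIID proper $2$-coloring of $T'$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} D.~Aldous and R.~Lyons, Processes on unimodular random networks, \emph{Electron. J. Probab.} 12 (2007).

\bibitem{BHT1} F.~Bencs, A.~Hru\v{s}kov\'a and L.~M.~T\'oth, Factor-of-iid Schreier decorations of lattices in Euclidean spaces, arXiv:2101.12577.

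\bibitem{BHT2} F.~Bencs, A.~Hru\v{s}kov\'a and L.~M.~T\'oth, Factor-of-iid balanced orientation of non-amenable graphs, arXiv:2106.12530.

\bibitem{BFK} I.~Benjamini, M.~Fraczyk and G.~Kun, Expander spanning subgraphs with large girth, preprint (2021).

\bibitem{Ber} A.~Bernshteyn, Measurable versions of the Lov\'asz Local Lemma, \emph{Adv. Math.} 353 (2019); arXiv:1604.07349.

\bibitem{BL} Y.~Bilu and N.~Linial, Lifts, discrepancy and nearly optimal spectral gap, \emph{Combinatorica} 26 (2006).

\bibitem{BKS} M.~Bowen, G.~Kun and M.~Sabok, Perfect matchings in hyperfinite graphings, arXiv:2106.01988.

\bibitem{CI} I.~Chifan and A.~Ioana, Ergodic subequivalence relations induced by a Bernoulli action, \emph{Geom. Funct. Anal.} 20 (2010).

\bibitem{CLP} E.~Cs\'oka, G.~Lippner and O.~Pikhurko, K\H{o}nig's line coloring and Vizing's theorems for graphings, \emph{Forum Math. Sigma} 4 (2016).

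\bibitem{EL} G.~Elek and G.~Lippner, Borel oracles. An analytical approach to constant-time algorithms, \emph{Proc. Amer. Math. Soc.} 138 (2010).

\bibitem{FJ} A.~Ferber and V.~Jain, 1-factorizations of pseudorandom graphs, \emph{Random Structures Algorithms} 57 (2020).

\bibitem{GL} D.~Gaboriau and R.~Lyons, A measurable-group-theoretic solution to von Neumann's problem, \emph{Invent. Math.} 177 (2009).

\bibitem{GP} J.~Greb\'ik and O.~Pikhurko, Measurable versions of Vizing's theorem, \emph{Adv. Math.} 374 (2020).

\bibitem{HSS} B.~Haeupler, B.~Saha and A.~Srinivasan, New constructive aspects of the Lov\'asz Local Lemma, \emph{J. ACM} 58 (2011).

\bibitem{KST} A.~S.~Kechris, S.~Solecki and S.~Todorcevic, Borel chromatic numbers, \emph{Adv. Math.} 141 (1999).

\bibitem{Kun} G.~Kun, Expanders have a spanning Lipschitz subgraph with large girth, arXiv:1303.4982.

\bibitem{Lyons} R.~Lyons, Factors of IID on trees, \emph{Combin. Probab. Comput.} 26 (2017).

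\bibitem{LN} R.~Lyons and F.~Nazarov, Perfect matchings as IID factors on non-amenable groups, \emph{European J. Combin.} 32 (2011).

\bibitem{MT} R.~A.~Moser and G.~Tardos, A constructive proof of the general Lov\'asz Local Lemma, \emph{J. ACM} 57 (2010).

\bibitem{Thom} A.~Thom, A remark about the spectral radius, arXiv:1306.1767.

\bibitem{Thornton} R.~Thornton, Orienting Borel graphs, \emph{Proc. Amer. Math. Soc.} 150 (2022).

\bibitem{Toth} L.~M.~T\'oth, Invariant Schreier decorations of unimodular random networks, arXiv:1906.03137.

\bibitem{Vizing} V.~G.~Vizing, Critical graphs with given chromatic class, \emph{Diskret. Analiz} 5 (1965).

\end{thebibliography}

\end{document}
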